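\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{df}[theo]{Definition}
\newtheorem*{claim}{Claim}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\rL}{\mathrm{L}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\red}{\mathrm{red}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\QHreg}{\mathcal{QH}_{\mathrm{reg}}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
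\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\actson}{\curvearrowright}
\newcommand{\ot}{\otimes}
\newcommand{\ovt}{\mathbin{\overline{\otimes}}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\Bt}{\widetilde{B}}

\begin{document}

\title{Unique Cartan decomposition without conditional expectations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Houdayer and Vaes proved that $\rL^\infty(X)$ is the unique Cartan subalgebra of $M=\rL^\infty(X)\rtimes\Gamma$ for the nonamenable free ergodic nonsingular actions of a class of groups containing all hyperbolic groups, with a similar result for direct products. We remove the assumption that the subalgebra is the range of a normal conditional expectation: every regular maximal abelian subalgebra of $M$ is unitarily conjugate to $\rL^\infty(X)$ or to its amplification by $\rL^\infty[0,1]$. We also replace direct products by iterated extensions. For direct products, and with no nonamenability assumption on the action, we determine the largest regular amenable subalgebra of $M$ up to intertwining.
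\end{abstract}

\maketitle

\section{Introduction and main results}

A von Neumann subalgebra $A\subset M$ is \emph{regular} if the group $\cN_M(A)$ of unitaries in $M$ that normalize $A$ generates $M$. A \emph{Cartan subalgebra} is a regular maximal abelian subalgebra (masa) that is moreover \emph{with expectation}, i.e.\ the range of a faithful normal conditional expectation. The last condition is automatic in a $\mathrm{II}_1$ factor, but it is a real restriction in infinite factors. It excludes $\rL^\infty[0,1]\subset\B(\rL^2[0,1])$, as well as $\rL^\infty(Y)\subset \rL^\infty(Y)\rtimes G$ for a free action of a nondiscrete locally compact group $G$.

The first $\mathrm{II}_1$ factors with a unique Cartan subalgebra up to unitary conjugacy were found by Ozawa and Popa \cite{OP07}. After further work in \cite{Oz10,CS11}, Popa and Vaes \cite{PV11,PV12} obtained uniqueness for all free ergodic probability measure preserving (pmp) actions of nonamenable weakly amenable groups in the class $\QHreg$ of \cite{CS11}, and of their direct products. This includes the nonelementary hyperbolic groups. In the pmp case, the result was extended to certain iterated extensions in \cite{CIK13} and to weakly amenable properly proximal groups in \cite{BIP18}. For recent progress on relatively hyperbolic groups and on Bernoulli actions, see \cite{CTY26} and \cite{Zh26}.

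Houdayer and Vaes treated nonsingular actions. Their main theorem \cite[Theorem A]{HV12} concerns a free ergodic nonsingular action of a product $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ of weakly amenable groups in $\QHreg$. It says that $\rL^\infty(X)\rtimes\Gamma$ has a unique Cartan subalgebra unless one of the algebras $\rL^\infty(X)\rtimes\Gamma_i$ is amenable. Brothier, Deprez and Vaes \cite{BDV17} generalized this to locally compact groups and weakened the hypothesis on the action. Further type III results can be found in \cite{BHR12,Is19}. In all these papers, the unknown subalgebra is assumed to be with expectation. This is what allows one to pass to continuous cores and to use tracial methods.

We prove that the expectation is not needed. There is one obvious new example to take into account. Write $\Mt=M\ovt\B(\ell^2)$, identify $M$ with the corner $M\ot e_{11}$ of $\Mt$, and fix a diffuse masa $\cL\subset\B(\ell^2)$. If $M$ is an infinite factor, choose $w\in\Mt$ with $w^*w=1\ot e_{11}$ and $ww^*=1$. For a Cartan subalgebra $B\subset M$, we call
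$$w^*(B\ovt\cL)w\subset M$$
the \emph{diffuse amplification} of $B$. It is a regular masa without expectation, and it is well defined up to unitary conjugacy.

Given unital von Neumann subalgebras $A,N\subset M$, we write $A\lesssim_M N$ if there exist a unital normal $*$-homomorphism $\theta:A\to N\ovt\B(\ell^2)$ and an element $v\in\Mt$ such that
$$v^*v=1\ot e_{11}\qquad\text{and}\qquad va=\theta(a)v\quad\text{for all } a\in A .$$
This is a global form of Popa's intertwining \cite{Po03} that makes sense for arbitrary subalgebras.

\begin{letterthm}\label{thmA}
Let $\Gamma=\Gamma_1\times\cdots\times\Gamma_n$ be a product of weakly amenable groups in $\QHreg$, let $\Gamma\actson(X,\mu)$ be a free ergodic nonsingular action on a standard measure space, and put $M=\rL^\infty(X)\rtimes\Gamma$. Write $\widehat\Gamma_i=\prod_{j\neq i}\Gamma_j$. Let $I$ be the set of indices $i$ for which the action $\Gamma_i\actson\rL^\infty(X)^{\widehat\Gamma_i}$ is amenable, and put $\Gamma_I=\prod_{i\in I}\Gamma_i$.
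\begin{enumerate}
\item The subalgebra $R=\rL^\infty(X)\rtimes\Gamma_I$ is regular and amenable, and \emph{every} regular amenable von Neumann subalgebra $A\subset M$ satisfies $A\lesssim_M R$.
\item Assume that $I=\emptyset$. This holds in particular if none of the algebras $\rL^\infty(X)\rtimes\Gamma_i$ is amenable. Let $A\subset M$ be \emph{any} regular masa. Then either $A$ is unitarily conjugate to $\rL^\infty(X)$, or $M$ is infinite and $A$ is unitarily conjugate to the diffuse amplification of $\rL^\infty(X)$.
\end{enumerate}
\end{letterthm}

For masas with expectation, statement (2) gives back \cite[Theorem A]{HV12}, together with its refinement in \cite{BDV17} in the case of discrete groups. Statement (1) makes no nonamenability assumption, and it is optimal because $A=R$ is allowed. When $I\neq\emptyset$, the set $I$ does not decide whether the Cartan subalgebra is unique. For $\Z\times\F_2$, uniqueness fails for product actions and holds for Bernoulli actions \cite{Zh26}.

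Our method applies equally well to iterated extensions. In the following theorem, the $\Lambda_i$ need not be normal in $\Gamma$, and $\Gamma$ itself is not assumed to be weakly amenable.

\begin{letterthm}\label{thmB}
Let $\{e\}=\Lambda_0\lhd\Lambda_1\lhd\cdots\lhd\Lambda_n=\Gamma$ be countable groups with weakly amenable quotients $\Gamma_i=\Lambda_i/\Lambda_{i-1}$. Let $\Gamma\actson(X,\mu)$ be a free ergodic nonsingular action on a standard measure space, and write $\rL^\infty(X_i)=\rL^\infty(X)^{\Lambda_{i-1}}$. Assume that for every $i$, one of the following holds.
\begin{itemize}
\item The group $\Gamma_i$ belongs to $\QHreg$, and its action is nonamenable on every non-negligible invariant subset of $X_i$.
\item The group $\Gamma_i$ is properly proximal and preserves a probability measure in the measure class of $X_i$.
\end{itemize}
Then every regular masa of $M=\rL^\infty(X)\rtimes\Gamma$ is unitarily conjugate to $\rL^\infty(X)$ or, when $M$ is infinite, to its diffuse amplification.
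\end{letterthm}

Applying Theorem \ref{thmA} to the actions of $\F_2$ constructed in \cite{HV12}, we obtain the following.

\begin{lettercor}\label{corC}
There exist factors of type $\mathrm{II}_\infty$ and of every type $\mathrm{III}_\lambda$, $0\leq\lambda\leq1$, that have exactly two regular masas, both up to unitary conjugacy and up to conjugacy by an automorphism. In the type $\mathrm{III}_0$ case, the flow of weights can be prescribed.
\end{lettercor}

The proofs use neither traces nor continuous cores, and they do not rely on the dichotomy theorem of \cite{PV12}. An amenable subalgebra $A\subset B\rtimes\Gamma$ gives a representation of the C$^*$-algebra $C=(A\ot_{\min}B^{\mathrm{op}})\rtimes_\red\Gamma$, and the normalizer of $A$ acts by automorphisms of $C$. Weak amenability yields a completely bounded projection from a suitable ultrapower onto $C^{**}$ that commutes with these automorphisms. The main point is Theorem \ref{thm.expectation}, which turns such a projection into a conditional expectation \emph{without losing equivariance}. Without equivariance, this type of result is due to Christensen and Sinclair \cite{CS94,CS95} and to Pisier \cite{Pi95}. Our proof combines the averaging operations of \cite{CS95} with Ozawa's idea \cite{Oz10} of using an optimal constant and the parallelogram law. The subsequent passage to positive vectors in a standard form is modeled on \cite{OP07,PV12}, and the boundary algebra that we use comes from \cite{BIP18}.

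We do not remove the weak amenability of the groups $\Gamma_i$. In particular, lattices in simple Lie groups of higher rank are not covered. In Theorem \ref{thmA}, this hypothesis cannot simply be deleted: the group $\Z^2\rtimes\mathrm{SL}_2(\Z)$ belongs to $\QHreg$ by \cite{Oz08}, and it has a free ergodic pmp action whose crossed product has two nonconjugate Cartan subalgebras \cite{OP08}.

\section{Preliminaries}

Subalgebras are unital unless stated otherwise. Conditional expectations need not be faithful, except in the expression ``with expectation''.

\subsection{Weakly amenable groups and boundary maps}

A countable group $G$ is \emph{weakly amenable} if there are finitely supported functions $\varphi_k:G\to\mathbb{C}$, tending to $1$ pointwise, whose Fourier multipliers on $\rL G$ have uniformly bounded cb norms. This property passes to finite direct products and implies exactness. We only need the following two facts about an exact group $G$ in $\QHreg$; see \cite[Proposition 2.7]{PV12} and \cite[Theorem 5.1.7]{BO08}. We denote by $\ell_g$ and $r_g$ the left and right translations on $\ell^\infty(G)$, so that $\ell_g\delta_s=\delta_{gs}$ and $r_g\delta_s=\delta_{sg^{-1}}$.
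\begin{itemize}
\item[(S1)] There is a map $\zeta:G\to\Prob(G)$ with $\lim_{k\to\infty}\|\zeta(gkh)-g\cdot\zeta(k)\|_1=0$ for all $g,h\in G$.
\item[(S2)] There is a sequence of finitely supported families $(f_{k,s})_{s\in G}$ in $\ell^\infty(G)_+$ with $\sum_sf_{k,s}=1$ and $\lim_k\bigl\|\sum_s|\ell_gf_{k,s}-f_{k,gs}|\bigr\|_\infty=0$ for all $g\in G$.
\end{itemize}

A nonsingular action $G\actson(Y,\nu)$ is \emph{amenable} if there are measurable maps $m_k:Y\to\Prob(G)$ such that $\|m_k(gy)-g\cdot m_k(y)\|_1\to0$ in measure for every $g\in G$, where we take $\nu$ to be a probability measure. This is equivalent to the amenability of $\rL^\infty(Y)\rtimes G$; see \cite{AD87}.

Extend $\ell_g$ and $r_g$ to the bidual $\ell^\infty(G)^{**}$, and put $p_0=\sum_{s\in G}\delta_s$, the sum being taken in the bidual. Define
$$\cB_G=\{f\in(1-p_0)\,\ell^\infty(G)^{**}\mid r_gf=f\text{ for all }g\in G\}.$$
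This is a von Neumann algebra with unit $1-p_0$, on which $G$ acts by left translation. If $G$ is properly proximal, then $\cB_G$ has no invariant state \cite[Theorem 4.3]{BIP18}.

\begin{df}
Let $G$ act on an abelian von Neumann algebra $Z$. A \emph{boundary map} for this action is a nonzero positive $G$-equivariant linear map $\cB_G\to Z$. It is not required to be normal.
\end{df}

\begin{lem}\label{lem.boundary}
Let $G\actson(Y,\nu)$ be a nonsingular action and put $Z=\rL^\infty(Y)$.
\begin{enumerate}
\item If $G$ is properly proximal and the action is pmp, there is no boundary map.
\item Let $G=G_1\times\cdots\times G_m$ be a product of exact groups in $\QHreg$, and assume that there is a boundary map. Then there exist an index $i$ and a nonzero $G$-invariant projection $z\in Z$ such that $G_i\actson Z^{\widehat G_i}z$ is amenable.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Integrating a boundary map would give a nonzero invariant positive functional on $\cB_G$.

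(2) Let $\Psi$ be a boundary map. In $\ell^\infty(G)^{**}$, define the projections
$$q_i=1-\sum_{s\in G_i}1_{\{k\in G\,\mid\, k_i=s\}} .$$
They are left and right invariant, and $\prod_i(1-q_i)=p_0$. So $q_i\in\cB_G$ and $\sum_iq_i\geq1-p_0$. Fix $i$ with $\Psi(q_i)\neq0$.

Take $\zeta$ as in (S1) for $G_i$. For $f\in\ell^\infty(G_i)$, define $\tilde f\in\ell^\infty(G)$ by $\tilde f(k)=\sum_sf(s)\,\zeta(k_i)(s)$. For $g\in G$, the functions $r_g\tilde f-\tilde f$ and $\ell_g\tilde f-(\ell_{g_i}f)^\sim$ depend only on $k_i$ and tend to zero as $k_i\to\infty$. They are therefore annihilated by $q_i$. Hence $\tilde fq_i\in\cB_G$, and $\Theta(f)=\Psi(\tilde fq_i)$ defines a positive $G_i$-equivariant map $\ell^\infty(G_i)\to Z^{\widehat G_i}$.

The element $\Theta(1)$ is nonzero and $G$-invariant. Let $z$ be a nonzero spectral projection on which it is invertible, and replace $\Theta$ by the unital map $\Theta(1)^{-1}z\,\Theta(\,\cdot\,)$ into $Z^{\widehat G_i}z$. We have $|\Theta(f)|\leq\Theta(|f|)$ for real $f$. So, with $f_{k,s}$ as in (S2) for $G_i$, the maps $m_k(y)(s)=\Theta(f_{k,s})(y)$ show that the action is amenable.
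\end{proof}

\subsection{Standard forms and ultrapowers}\label{sec.standard}

We write $(N,\rL^2(N),J,\rL^2(N)_+)$ for the standard form of a von Neumann algebra $N$ \cite{Ha75}. Every $\psi\in N_*^+$ is given by a unique vector $\psi^{1/2}\in\rL^2(N)_+$. The \emph{canonical implementation} of an automorphism $\alpha$ is the unique unitary that implements $\alpha$ and preserves the cone. It maps $\psi^{1/2}$ to $(\psi\circ\alpha^{-1})^{1/2}$. For $\alpha=\Ad u$, it equals $uJuJ$.

Let $E:N\to Q$ be a normal conditional expectation. There is an isometry $U:\rL^2(Q)\to\rL^2(N)$ such that
\begin{equation}\label{eq.U}
U\psi^{1/2}=(\psi\circ E)^{1/2},\qquad Ux=xU,\qquad UJ=JU\qquad(\psi\in Q_*^+,\ x\in Q).
\end{equation}
For faithful $E$, this is the usual inclusion of standard forms \cite[Section IX.4]{Ta03}, and $UU^*$ is the Jones projection. In general, the support $s$ of $E$ commutes with $Q$, and one applies the faithful case to $Q\cong Qs\subset sNs$, using that $sNs$ acts standardly on $sJsJ\,\rL^2(N)$. If an automorphism $\alpha$ of $N$ commutes with $E$, then \eqref{eq.U} shows that $U$ intertwines the canonical implementations of $\alpha|_Q$ and $\alpha$.

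Let $\omega$ be a free ultrafilter on $\N$ and let $\cH=\rL^2(N)_\omega$ be the Hilbert space ultrapower. The \emph{Groh--Raynaud ultrapower} of $N$ is the von Neumann algebra $\cF\subset\B(\cH)$ generated by the operators $(x_k)_\omega$, where $(x_k)$ runs through the bounded sequences in $N$. By a theorem of Raynaud \cite{Ra02} (see also \cite[Section 3]{AH12}), the algebra $\cF$ acts standardly on $\cH$, with conjugation and cone given by the ultrapowers of $J$ and $\rL^2(N)_+$.

\subsection{Intertwining without expectations}

For a crossed product $M=B\rtimes\Gamma$ acting on $\rL^2(M)$, we put $\rho_g=Ju_gJ$. The next lemma is a version of the intertwining criterion in terms of the dual operator valued weight; compare \cite{HI15,BH16}.

\begin{lem}\label{lem.intertwine}
Let $\Gamma$ be a countable group acting on a von Neumann algebra $B$, and let $\Sigma<\Gamma$ be a subgroup. Put $M=B\rtimes\Gamma$ and $N=B\rtimes\Sigma$. Let $A\subset M$ be a von Neumann subalgebra. If there is a positive operator $h\in A'\cap(JNJ)'$ with $\sum_{g\in\Gamma/\Sigma}\rho_gh\rho_g^*=1$, then $A\lesssim_MN$.
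\end{lem}

\begin{proof}
Let $E_N:M\to N$ be the canonical expectation and $e_N$ its Jones projection. Let $S$ be a set of representatives for $\Gamma/\Sigma$. Then
$$\sum_{g\in S}u_ge_Nu_g^*=1=\sum_{k\in S}\rho_ke_N\rho_k^* ,$$
and $\theta(a)_{g,l}=E_N(u_g^*au_l)$ defines a unital normal $*$-homomorphism $\theta:A\to N\ovt\B(\ell^2S)$.

Put $y_g=e_Nu_g^*h^{1/2}\in(JNJ)'$, so that $\sum_{g\in S}y_g^*y_g=h$. Define $v_g=\sum_{k\in S}\rho_ky_g\rho_k^*$. The terms of this sum have orthogonal ranges, and for $\xi\in\rL^2(M)$,
$$\sum_{g,k\in S}\|\rho_ky_g\rho_k^*\xi\|^2=\sum_{k\in S}\langle\rho_kh\rho_k^*\xi,\xi\rangle=\|\xi\|^2 .$$
So the sum converges strongly and $\sum_gv_g^*v_g=1$. Each term $\rho_ky_g\rho_k^*$ commutes with $JBJ$ and depends only on $k\Sigma$. Thus $v_g$ commutes with $JBJ$ and with $\rho(\Gamma)$, which means that $v_g\in M$.

Since $h$ commutes with $a\in A$, we have $y_ga=\sum_l\theta(a)_{g,l}\,y_l$. Conjugating by $\rho_k\in M'$ and summing over $k$, we get $v_ga=\sum_l\theta(a)_{g,l}\,v_l$. The column $v=(v_g)_{g\in S}$ is the required element. If $S$ is finite, we replace $\theta$ by an infinite multiple and extend $v$ by zeros.
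\end{proof}

For Cartan subalgebras, intertwining implies unitary conjugacy. This is due to Popa in the finite case and is \cite[Theorem 2.5]{HV12} in general. Without an expectation, exactly one other possibility appears.

\begin{prop}\label{prop.masa}
Let $M$ be a factor with separable predual, $B\subset M$ a Cartan subalgebra and $A\subset M$ a regular masa with $A\lesssim_MB$. Then either $A$ is unitarily conjugate to $B$, or $M$ is infinite and $A$ is unitarily conjugate to the diffuse amplification of $B$.

If $M$ is infinite, the diffuse amplification of $B$ is a regular masa that is not the range of any normal conditional expectation.
\end{prop}

\begin{proof}
Put $\Bt=B\ovt\B(\ell^2)$ and $B_1=B\ot1$. Then $B_1=\cZ(\Bt)$ and $B_1'\cap\Mt=\Bt$. Take $\theta:A\to\Bt$ and $v$ witnessing $A\lesssim_MB$.

\smallskip
\emph{Step 1: conjugating $A$ into a corner of $\Bt$.} Put $P=\theta(A)'\cap\Mt$. Since $B_1\subset P$, we have $\cZ(P)\subset\Bt$. The projection $vv^*$ belongs to $P$. It is abelian in $P$, because $v^*Pv\subset A'\cap M=A$. Let $c$ be its central support in $P$, so that $Pc$ is of type I.

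There is a faithful normal state on $\Mt$ whose centralizer contains $B_1$. Restricting it to $Pc$, we see that $B_1c\subset Pc$ is with expectation. By \cite[Lemma 2.2]{HV12}, the relative commutant of an abelian subalgebra with expectation in a type I algebra contains a partition of unity into projections that are abelian in the ambient algebra. So $c=\sum_jp_j$, where the $p_j\in P\cap\Bt$ are abelian in $P$.

Choose a partition $c=\sum_jc_j$ in $\cZ(P)$ with $c_j$ below the central support of $p_j$. Then $p=\sum_jp_jc_j$ belongs to $P\cap\Bt$ and is abelian in $P$ with central support $c$. Hence there is $t\in P$ with $t^*t=vv^*$ and $tt^*=p$. Put $w=tv$. Then $w^*w=1\ot e_{11}$, $ww^*=p$, and
$$A_1:=wAw^*=\theta(A)p\subset p\Bt p .$$
The algebra $A_1$ is a masa in $p\Mt p$. So it is a masa in $p\Bt p$, and it contains $B_1p$.

\smallskip
\emph{Step 2: the case where $A_1r=B_1r$ for some nonzero projection $r\in A_1$.} Here $B_1r$ is both central and maximal abelian in $r\Bt r$. So $r$ is an abelian projection of $\Bt$, and it is equivalent in $\Bt$ to $q\ot e_{11}$ for some projection $q\in B$. Composing this equivalence with $w$, we find a nonzero partial isometry $x\in M$ with $f:=x^*x\in A$, $xx^*=q$ and $xAx^*=Bq$. In particular, $Af\subset fMf$ is with expectation.

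Since $A$ is regular and $M$ is a factor, there is a partition of unity $(f_k)$ in $A$ with $f_k\leq u_kfu_k^*$ for some $u_k\in\cN_M(A)$. We then have faithful normal conditional expectations $E_k:f_kMf_k\to Af_k$, and $y\mapsto\sum_kE_k(f_kyf_k)$ is a faithful normal conditional expectation onto $A$. So $A$ and $B$ are Cartan subalgebras with conjugate corners. By \cite[Theorem 2.5]{HV12}, they are unitarily conjugate.

\smallskip
\emph{Step 3: the remaining case.} We use the following observation twice.

\begin{claim}
Let $p\in\Bt$ be a projection with central support $q\ot1$. Let $A_1\subset p\Bt p$ be a masa such that $A_1r\neq B_1r$ for all nonzero projections $r\in A_1$. Then there is $s\in\Bt$ with $s^*s=p$, $ss^*=q\ot1$ and $sA_1s^*=Bq\ovt\cL$.
\end{claim}

Indeed, the assumption says that the conditional measures of $A_1$ over $B_1p\cong Bq$ are nonatomic. By Rokhlin's theorem (see \cite[Lemma 5.3]{HV12}), there is an isomorphism $\beta:A_1\to Bq\ovt\cL$ with $\beta((b\ot1)p)=bq\ot1$ for all $b\in B$. Represent $\Bt$ on $\rL^2(B)\ot\ell^2$, where it is the commutant of $B_1$. Then $A_1$ and $Bq\ovt\cL$ are maximal abelian in the algebras of all bounded operators on the ranges of $p$ and $q\ot1$, respectively. So $\beta$ is implemented by a unitary $s$ between these ranges. Viewed as a partial isometry, $s$ commutes with $B_1$ and hence belongs to $\Bt$. This proves the claim.

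By the claim, we may change $w$ so that $p=q\ot1$ and $A_1=Bq\ovt\cL$. Choose a sequence $u_k\in\cN_M(B)$ with $\bigvee_ku_kqu_k^*=1$, and nonzero projections $d_k\in\cL$ with sum $1$. The unitary $y=\sum_ku_k\ot d_k$ normalizes $B\ovt\cL$. The projection $p'=ypy^*\in B\ovt\cL$ has central support $1$ in $\Bt$, and $yA_1y^*=(B\ovt\cL)p'$. Since $\cL$ is diffuse, the claim applies to this masa. We obtain $w'\in\Mt$ with $w'^*w'=1\ot e_{11}$, $w'w'^*=1$ and $w'Aw'^*=B\ovt\cL$. So $M$ is infinite and $A$ is a diffuse amplification of $B$.

\smallskip
For the last statement, realize $\cL$ as $\rL^\infty(\mathbb{T})$ acting on $\rL^2(\mathbb{T})$. Together with the rotations, it generates $\B(\rL^2(\mathbb{T}))$. So $B\ovt\cL$ is a regular masa of $\Mt$. Suppose that $E:\Mt\to B\ovt\cL$ is a normal conditional expectation, and let $\tau$ be a normal state on $B$. Then $x\mapsto(\tau\ot\id)E(1\ot x)$ is a normal conditional expectation of $\B(\ell^2)$ onto a diffuse masa, which is impossible.
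\end{proof}

\section{Equivariant conditional expectations}

In the following theorem, the group $\cG$ is arbitrary. It need not be amenable and need not preserve any state.

\begin{theo}\label{thm.expectation}
Let $Q\subset\cF$ be von Neumann algebras and let $\cG$ be a group of automorphisms of $\cF$ that globally preserve $Q$. Let $T:\cF\to Q$ be a normal completely bounded $\cG$-equivariant map with $T|_Q=\id$. Then there is a normal $\cG$-equivariant conditional expectation $E:\cF\to Q$.
\end{theo}

\begin{proof}
Represent $Q$ faithfully and normally on a Hilbert space $H$, and put $\kappa=\|T\|_\cb$. By the factorization theorem for completely bounded maps \cite[Theorem B.7]{BO08}, we can write $T=W^*\pi(\,\cdot\,)V_0$. Here $\pi:\cF\to\B(K)$ is a representation, and $V_0,W:H\to K$ satisfy $\|W\|\leq1$ and $\|V_0\|\leq\kappa$. Since $T$ is normal, we may discard the singular part of $\pi$ and assume that $\pi$ is normal. We keep $\pi$ and $W$ fixed throughout the proof.

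\smallskip
\emph{Step 1: an equivariant right module map.} Consider pairs $(S,q)$, where $S:\cF\to Q$ is linear with $S|_Q=\id$, and $q\in Q_+$. Call such a pair \emph{admissible} if for every $\alpha\in\cG$, there is an operator $V_\alpha:H\to K$ with
$$\alpha\circ S\circ\alpha^{-1}=W^*\pi(\,\cdot\,)V_\alpha\qquad\text{and}\qquad V_\alpha^*V_\alpha\leq\alpha(q).$$
In that case $S$ is normal. The pair $(T,\kappa^21)$ is admissible, and increasing $q$ preserves admissibility. We have three more stability properties.
\begin{itemize}
\item[(a)] If $(S,q)$ is admissible and $\alpha\in\cG$, then $(\alpha\circ S\circ\alpha^{-1},\alpha(q))$ is admissible.
\item[(b)] Let $(S_j,q_j)$ be admissible pairs with $\sup_j\|q_j\|<\infty$, and let $m_j\in Q$ satisfy $\sum_jm_jm_j^*=1$. Then
$$\Bigl(\sum_jS_j(\,\cdot\,m_j)m_j^*\ ,\ \sum_jm_jq_jm_j^*\Bigr)$$
is admissible. The index set may be infinite.
\item[(c)] Let $(S_1,q)$ and $(S_2,q)$ be admissible. Let $x\in\cF$ with $\|x\|\leq1$, and put $d=\frac12(S_1(x)-S_2(x))$. Then $(\frac12(S_1+S_2),\,q-d^*d)$ is admissible.
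\end{itemize}
Property (a) is immediate. For (b), take
$$V_\alpha=\sum_j\pi(\alpha(m_j))\,V_{j,\alpha}\,\alpha(m_j)^* .$$
This is the product of a contractive row, a bounded diagonal operator and an isometric column. So the sum converges strongly, as does the sum defining the map in (b), and
$$V_\alpha^*V_\alpha\leq\sum_j\alpha(m_j)V_{j,\alpha}^*V_{j,\alpha}\alpha(m_j)^*\leq\alpha\Bigl(\sum_jm_jq_jm_j^*\Bigr).$$
For (c), put $V_\pm=\frac12(V_{1,\alpha}\pm V_{2,\alpha})$. By the parallelogram law, $V_+^*V_++V_-^*V_-\leq\alpha(q)$. Since $\alpha(d)=W^*\pi(\alpha(x))V_-$, we have $\alpha(d^*d)\leq V_-^*V_-$. Hence $V_+^*V_+\leq\alpha(q-d^*d)$, which proves (c).

Let $\cI$ be the set of $c\in\cZ(Q)$ with $0\leq c\leq\kappa^21$ for which some pair $(S_c,c)$ is admissible. Applying (b) with two complementary central projections, we see that $\cI$ is closed under taking the minimum of two elements. View $\cI$ as a decreasing net, with infimum $c_0$. Along a cofinal ultrafilter, take pointwise ultraweak limits of the maps $S_c$ and weak limits of the corresponding operators $V_\alpha$. Since the norm of $K$ is weakly lower semicontinuous, we obtain an admissible pair $(S,c_0)$. So $c_0$ is the least element of $\cI$. By (a), it is $\cG$-invariant.

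We claim that $S$ is the only map for which $(S,c_0)$ is admissible. Otherwise, (c) gives an admissible pair $(S',c_0-d^*d)$ with $0\neq d\in Q$. Take $\delta>0$ and a nonzero projection $e\in Q$ with $d^*d\geq\delta e$. Let $z$ be the central support of $e$. Choose partial isometries $m_j\in Q$ with $m_j^*m_j\leq e$ and $\sum_jm_jm_j^*=z$, and add $1-z$ to this family. For the enlarged family,
$$\sum_jm_j(c_0-d^*d)m_j^*\leq c_0-\delta z .$$
So (b) implies that $c_0-\delta z\in\cI$, a contradiction.

By uniqueness and (a), the map $S$ is $\cG$-equivariant. By uniqueness and (b), we have $S(xu)u^*=S(x)$ for all $x\in\cF$ and $u\in\cU(Q)$. So $S$ is a right $Q$-module map.

\smallskip
\emph{Step 2: normalization.} By a \emph{column} we mean a family $x=(x_j)$ in $\cF$ with $\sum_jx_j^*x_j\leq1$. For a column $x$, put $a_x=\sum_jS(x_j)^*S(x_j)\in Q$. The factorization of $S$ gives $a_x\leq\kappa^21$. The central upper bounds of all the $a_x$ are closed under finite minima and decreasing limits, so there is a least one, say $\gamma$. It is $\cG$-invariant, and $\gamma\geq1$ because $S(1)=1$.

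Replace $S$ by $S(\,\cdot\,)\gamma^{-1/2}$. This is still an equivariant right $Q$-module map of the form $W^*\pi(\,\cdot\,)V$, though it need not be unital. The least central upper bound of the $a_x$ is now $1$.

We claim that for every $0<\eps<1$, there is a column $x$ with $a_x\geq1-\eps$. Let $\cP$ be the set of projections $e\in Q$ for which there is a column $y$ with $\sum_jy_j^*y_j\leq e$ and $a_y\geq(1-\eps)e$. Concatenating columns shows that $\cP$ is closed under orthogonal sums. Multiplying them on the right by partial isometries in $Q$ shows that $\cP$ is closed under subequivalence.

Let $z\in Q$ be a nonzero central projection. Since $1-\eps z$ is not an upper bound, there is a column $x$ for which $e=z\,1_{(1-\eps,\infty)}(a_x)$ is nonzero. The column $(x_je)$ shows that $e\in\cP$. By comparison of projections, every nonzero projection of $Q$ therefore dominates a nonzero element of $\cP$. A maximality argument gives $1\in\cP$, proving the claim.

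\smallskip
\emph{Step 3: the absolute value of $S$.} For a column $x$, define $E_x:\cF\to Q$ by
$$E_x(y)=\sum_jS(x_j)^*S(x_jy)=V^*\Bigl(\sum_j\pi(x_j)^*WW^*\pi(x_j)\Bigr)\pi(y)V .$$
This is a normal right $Q$-module map.

Let $\psi$ be a normal state on $Q$. For every finite family $(y_j)$ in $\cF$, we have $\sum_j\psi(S(y_j)^*S(y_j))\leq\|\sum_jy_j^*y_j\|$. So on the state space of $\cF$, the functions
$$\phi\mapsto\sum_j\bigl(\phi(y_j^*y_j)-\psi(S(y_j)^*S(y_j))\bigr)$$
form a convex cone of continuous affine functions, each having a nonnegative maximum. By the Hahn--Banach theorem, there is a state $\tilde\psi$ on $\cF$ with
$$\psi(S(y)^*S(y))\leq\tilde\psi(y^*y)\qquad\text{for all }y\in\cF .$$
Let $x$ be a column with $a_x\geq1-\eps$, and consider the sesquilinear form
$$b(y,y')=\tilde\psi(y^*y')-\sum_j\psi\bigl(S(x_jy)^*S(x_jy')\bigr).$$
Applying the previous inequality to the elements $x_jy$ and summing over finite sets of indices, we get $0\leq b(y,y)\leq\|y\|^2$. Also $b(1,1)\leq\eps$. By the Cauchy--Schwarz inequality,
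\begin{equation}\label{eq.CS}
|\tilde\psi(y)-\psi(E_x(y))|=|b(1,y)|\leq\sqrt\eps\,\|y\| .
\end{equation}
The state $\tilde\psi$ does not depend on $x$. Hence $\|E_x-E_{x'}\|\leq4\sqrt\eps$ whenever $a_x,a_{x'}\geq1-\eps$.

So as $\|1-a_x\|\to0$, the maps $E_x$ converge in norm to a normal right $Q$-module map $E:\cF\to Q$. By \eqref{eq.CS}, $\psi\circ E=\tilde\psi$ is a state for every normal state $\psi$. Thus $E$ is unital and positive. Being a right module map, it is the identity on $Q$, so it is a conditional expectation. Finally, for $\alpha\in\cG$ we have $\alpha\circ E_x\circ\alpha^{-1}=E_{\alpha(x)}$ and $a_{\alpha(x)}=\alpha(a_x)$. So $E$ is $\cG$-equivariant.
\end{proof}

\section{A dichotomy for representations of reduced crossed products}

The next theorem splits an arbitrary representation into a part that is controlled by a subgroup and a part that carries a boundary map. The essential feature is the invariance property (3).

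\begin{theo}\label{thm.key}
Let $\Sigma\lhd\Lambda$ be countable groups such that $G=\Lambda/\Sigma$ is weakly amenable, and write $\bar g=g\Sigma$. Let $\Lambda$ act on a unital C$^*$-algebra $D$. Put $C=D\rtimes_\red\Lambda$ and $C_0=D\rtimes_\red\Sigma$. Let $\cG$ be the group of automorphisms of $D$ that commute with the action of $\Lambda$, acting on $C$ by $\alpha(du_g)=\alpha(d)u_g$.

For every unital representation $\pi:C\to\B(H)$, there exist a positive operator $h\in\pi(C_0)'$ and a positive linear map $\Phi:\cB_G\to\pi(C)''\cap\pi(D)'$ with the following properties.
\begin{enumerate}
\item $\Phi(1-p_0)+\sum_{g\in\Lambda/\Sigma}\pi(u_g)h\pi(u_g)^*=1$.
\item $\Phi(\ell_{\bar g}f)=\pi(u_g)\Phi(f)\pi(u_g)^*$ for all $g\in\Lambda$ and $f\in\cB_G$.
\item If $u\in\cU(H)$ and $\Ad u\circ\pi=\pi\circ\alpha$ for some $\alpha\in\cG$, then $u$ commutes with the range of $\Phi$.
\end{enumerate}
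\end{theo}

\begin{proof}
Put $Q=C^{**}$ and extend the action of $\cG$ to $Q$.

\smallskip
\emph{Step 1: a $G$-graded von Neumann algebra.} By Fell's absorption principle, the formula $\Delta(du_g)=du_g\ot\lambda_{\bar g}$ defines an injective $*$-homomorphism $\Delta:C\to Q\ovt\rL G$. Put $N=\Delta(C)''$, $N_0=\Delta(C_0)''$ and $v_g=\Delta(u_g)$. The group $\cG$ acts on $N$ by $\alpha\ot\id$ and fixes every $v_g$.

Let $\tau$ be the trace of $\rL G$. The slice map $\id\ot\tau$ restricts to a faithful normal conditional expectation $N\to N_0$. It vanishes on $v_g$ for $g\notin\Sigma$, and it commutes with $\cG$ and with every $\Ad v_g$. Its Jones projection $e_0$ therefore commutes with $N_0$, with $JN_0J$, with every $v_gJv_gJ$, and with the canonical implementations of the elements of $\cG$.

The projections $P_{\bar g}=v_ge_0v_g^*$, $\bar g\in G$, are mutually orthogonal with sum $1$. Define a representation of $\ell^\infty(G)$ on $\rL^2(N)$ by $\sigma_0(f)=\sum_sf(s)P_s$. Its range commutes with $N_0$, with $JN_0J$ and with the canonical implementations of $\cG$. Moreover,
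\begin{equation}\label{eq.cov}
v_g\sigma_0(f)v_g^*=\sigma_0(\ell_{\bar g}f)\qquad\text{and}\qquad Jv_gJ\,\sigma_0(f)\,Jv_g^*J=\sigma_0(r_{\bar g}f).
\end{equation}
The second formula follows from $Jv_gJ\,e_0\,Jv_g^*J=v_g^*e_0v_g$.

\smallskip
\emph{Step 2: an equivariant expectation onto $Q$.} Take finitely supported functions $\varphi_k\to1$ on $G$ whose multipliers $\mathrm{m}_{\varphi_k}$ have cb norm at most $\kappa$. View $\varphi_k$ as the normal functional $\lambda_s\mapsto\varphi_k(s)$ on $\rL G$. Let $T_k:N\to Q$ be the restriction of $\id\ot\varphi_k$. It is normal and $\cG$-equivariant, and $T_k(\Delta(du_g))=\varphi_k(\bar g)du_g$.

On $\Delta(C)$, we have $\Delta\circ T_k=\id\ot\mathrm{m}_{\varphi_k}$. So $T_k$ has cb norm at most $\kappa$ on $\Delta(C)$, and hence on $N$ by Kaplansky's density theorem. It follows that $T_k(\Delta(x))\to x$ in norm for all $x\in C$.

Let $\cF$ be the Groh--Raynaud ultrapower of $N$, acting standardly on $\cH=\rL^2(N)_\omega$. The group $\cG$ acts on $\cF$. The canonical implementations for this action are the ultrapowers of those for $N$, since these ultrapowers preserve the cone.

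For $\psi\in Q_*$, write $\psi\circ T_k=\langle\,\cdot\,\xi_k,\eta_k\rangle$ with $\|\xi_k\|^2=\|\eta_k\|^2\leq\kappa\|\psi\|$. This shows that $(x_k)_\omega\mapsto\lim_\omega\psi(T_k(x_k))$ extends uniquely to a normal functional on $\cF$, of norm at most $\kappa\|\psi\|$. By duality, we obtain a normal map $T:\cF\to Q$ with
$$T((x_k)_\omega)=\lim_{k\to\omega}T_k(x_k)\quad\text{ultraweakly.}$$
It is $\cG$-equivariant, and $\|T\|_\cb\leq\kappa$, again by Kaplansky's theorem.

Let $\iota:Q\to\cF$ be the normal extension of the unital $*$-homomorphism $x\mapsto(\Delta(x))_\omega$ on $C$. It is $\cG$-equivariant. We have $T\circ\iota=\id$ on $C$, and hence on $Q$ by normality. So we may identify $Q$ with $\iota(Q)$. Theorem \ref{thm.expectation} provides a normal $\cG$-equivariant conditional expectation $E:\cF\to Q$. Let $U:\rL^2(Q)\to\cH$ be the associated isometry \eqref{eq.U}. It intertwines the left actions of $Q$, the right actions of $Q$, and the canonical implementations of $\cG$.

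\smallskip
\emph{Step 3: construction of $\Phi$ and $h$.} Let $\sigma:\ell^\infty(G)^{**}\to\B(\cH)$ be the normal extension of $f\mapsto(\sigma_0(f))_\omega$. The commutation and covariance relations of Step 1 pass to $\sigma$ by normality. Define operators on $\rL^2(Q)$ by
$$h_0=U^*\sigma(\delta_e)U\qquad\text{and}\qquad\Phi_0(f)=U^*\sigma(f)U\quad(f\in\cB_G).$$
Let $f\in\cB_G$. The operator $\sigma(f)$ commutes with $J\iota(D)J$. Since $f$ is right invariant, \eqref{eq.cov} shows that it also commutes with every $J\iota(u_g)J$. So it commutes with $J\iota(Q)J$. Hence $\Phi_0(f)$ commutes with the right action of $Q$, that is, $\Phi_0(f)\in Q$.

The other relations show that $\Phi_0(f)$ commutes with $D$, that it is fixed by $\cG$, and that $u_g\Phi_0(f)u_g^*=\Phi_0(\ell_{\bar g}f)$. They also show that $h_0$ commutes with $C_0$ and that
$$\sum_{g\in\Lambda/\Sigma}u_gh_0u_g^*=\sum_{s\in G}U^*\sigma(\delta_s)U=U^*\sigma(p_0)U=1-\Phi_0(1-p_0).$$

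Extend $\pi$ to a normal representation of $Q$. There exist a Hilbert space $K$ and an isometry $Y:H\to\rL^2(Q)\ot K$ with $Y\pi(x)=(x\ot1)Y$ for all $x\in Q$. Put $\Phi=\pi\circ\Phi_0$ and $h=Y^*(h_0\ot1)Y$. Then $h\in\pi(C_0)'$, and (1) and (2) hold. In the situation of (3), the equality $\Ad u\circ\pi=\pi\circ\alpha$ extends to $Q$. So $u\Phi(f)u^*=\pi(\alpha(\Phi_0(f)))=\Phi(f)$.
\end{proof}

\section{Proofs of Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{corC}}

Both theorems follow from the next result, in which the coefficient algebra is arbitrary.

\begin{theo}\label{thm.general}
Let $\Lambda_0\lhd\Lambda_1\lhd\cdots\lhd\Lambda_n=\Gamma$ be countable groups with weakly amenable quotients $G_i=\Lambda_i/\Lambda_{i-1}$. Let $\Gamma$ act on a von Neumann algebra $B$, and put $M=B\rtimes\Gamma$. Assume that none of the actions $G_i\actson\cZ(B)^{\Lambda_{i-1}}$ has a boundary map. Then every regular amenable von Neumann subalgebra $A\subset M$ satisfies $A\lesssim_MB\rtimes\Lambda_0$.
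\end{theo}

\begin{proof}
Represent $M$ on $\rL^2(M)$. Since $A$ is amenable, it is semidiscrete. So multiplication defines a representation $\pi:A\ot_{\min}A'\to\B(\rL^2(M))$; see \cite{Co76,EL77}. Let $\Gamma$ act on $D=A\ot_{\min}JBJ$ by $\id\ot\Ad\rho_g$. For every $i$, we have
$$D\rtimes_\red\Lambda_i=A\ot_{\min}J(B\rtimes_\red\Lambda_i)J\subset A\ot_{\min}A' .$$
Thus $\pi$ restricts to a representation of $D\rtimes_\red\Lambda_i$, in which the group acts by the unitaries $\rho_g$. Apply Theorem \ref{thm.key} to this representation and to $\Lambda_{i-1}\lhd\Lambda_i$. Denote the result by $h_i$ and $\Phi_i$.

Every $u\in\cN_M(A)$ implements the automorphism $\Ad u\ot\id$ of $D\rtimes_\red\Lambda_i$. By (3) and the regularity of $A$, the range of $\Phi_i$ commutes with $M$. It also commutes with $JBJ$. So $J\Phi_i(f)^*J\in B'\cap M$ for all $f\in\cB_{G_i}$.

Let $E_B:M\to B$ be the canonical expectation. The formula
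$$\Psi_i(f)=E_B(J\Phi_i(f)^*J)$$
defines a positive linear map $\cB_{G_i}\to\cZ(B)$, which is $\Lambda_i$-equivariant by (2). Since $\Lambda_{i-1}$ acts trivially on $\cB_{G_i}$, the range of $\Psi_i$ lies in $\cZ(B)^{\Lambda_{i-1}}$. By assumption, $\Psi_i=0$. As $E_B$ is faithful, $\Phi_i(1-p_0)=0$. So the positive operator $h_i$ commutes with $A$, $JBJ$ and $\rho(\Lambda_{i-1})$, and by (1),
\begin{equation}\label{eq.hi}
\sum_{g\in\Lambda_i/\Lambda_{i-1}}\rho_gh_i\rho_g^*=1 .
\end{equation}

For $1\leq i\leq n$, put
$$k_i=h_n^{1/2}\cdots h_{i+1}^{1/2}\;h_i\;h_{i+1}^{1/2}\cdots h_n^{1/2},$$
and put $k_{n+1}=1$. The operators $h_{i+1},\dots,h_n$ commute with $\rho(\Lambda_i)$. So \eqref{eq.hi} gives $\sum_{g\in\Lambda_i/\Lambda_{i-1}}\rho_gk_i\rho_g^*=k_{i+1}$. It follows that $\sum_{g\in\Gamma/\Lambda_0}\rho_gk_1\rho_g^*=1$. Since $k_1$ commutes with $A$ and with $J(B\rtimes\Lambda_0)J$, Lemma \ref{lem.intertwine} concludes the proof.
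\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
For $i\in I$, compose the maps witnessing the amenability of $\Gamma_i\actson\rL^\infty(X)^{\widehat\Gamma_i}$ with the corresponding factor map of $X$. We get $\widehat\Gamma_i$-invariant maps $m^i_k:X\to\Prob(\Gamma_i)$ that are asymptotically $\Gamma_i$-equivariant. So $\rL^\infty(X)\rtimes\Gamma_i$ is amenable for every $i\in I$, which justifies the second sentence of (2). The product measures $\bigotimes_{i\in I}m_k^i(x)$ show that $\Gamma_I\actson X$ is amenable. Hence $R$ is amenable. It is regular because $\Gamma_I$ is normal in $\Gamma$.

If $\Gamma_I=\Gamma$, there is nothing more to prove. Otherwise, the group $G=\prod_{i\notin I}\Gamma_i$ is weakly amenable and acts ergodically on $Z=\rL^\infty(X)^{\Gamma_I}$. Suppose that this action has a boundary map. In Lemma \ref{lem.boundary}(2), ergodicity forces $z=1$. So there is an $i\notin I$ for which $\Gamma_i\actson\rL^\infty(X)^{\widehat\Gamma_i}$ is amenable, contrary to the definition of $I$.

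Thus Theorem \ref{thm.general} applies to $\Gamma_I\lhd\Gamma$, and (1) follows. If $I=\emptyset$, then $R=\rL^\infty(X)$ is a Cartan subalgebra of the factor $M$. So (2) follows from (1) and Proposition \ref{prop.masa}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmB}]
By Lemma \ref{lem.boundary}, none of the actions $\Gamma_i\actson X_i$ has a boundary map. By Theorem \ref{thm.general}, every regular masa $A\subset M$ satisfies $A\lesssim_M\rL^\infty(X)$. We conclude by Proposition \ref{prop.masa}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Let $\Z\actson Y$ be a free ergodic nonsingular action on a nonatomic standard measure space. The corollary to \cite[Theorem A]{HV12} and its proof provide a free ergodic nonsingular action of $\F_2$ whose crossed product $M$ is nonamenable and has the same type and flow of weights as $\rL^\infty(Y)\rtimes\Z$. All the types and flows in the statement arise from such actions of $\Z$ \cite{Kr76}. By Theorem \ref{thmA}(2) with $n=1$, the factor $M$ has at most two regular masas up to unitary conjugacy. By Proposition \ref{prop.masa}, both occur and only one of them is with expectation. So they are not conjugate by an automorphism.
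\end{proof}

\end{document}
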